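\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\G}{\mathcal G}
\newcommand{\Co}{\mathcal C}
\newcommand{\Jet}{\mathcal J}
\newcommand{\En}{\mathcal E}
\newcommand{\Di}{\mathcal D}
\newcommand{\sz}{\mathfrak w}
\newcommand{\bF}{\mathbf F}
\newcommand{\bg}{\mathbf g}
\newcommand{\bu}{\mathbf u}
\newcommand{\bW}{\mathbf W}
\newcommand{\bR}{\mathbf R}
\newcommand{\bphi}{\boldsymbol\phi}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ls}{\lesssim_*}
\DeclareMathOperator{\sech}{sech}
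\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\artanh}{artanh}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\allowdisplaybreaks[1]

\begin{document}
\title{Nonlinear inviscid damping near zonal flows\\ of the 2D Euler equations on the rotating sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove nonlinear inviscid damping for the incompressible Euler equations on the rotating unit sphere. The base flow is any real analytic zonal flow whose angular velocity has non-vanishing derivative with respect to the height, and the rotation rate is arbitrary. The perturbation is small, real analytic and $m$-fold symmetric with $m$ large. There is no support condition, and the vorticity need not be monotone. The velocity converges to a zonal flow at Orr's rates, and the vorticity scatters to a sheared profile.

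The result covers the zonal Rossby--Haurwitz flow of degree two, near which damping is known to fail for two-fold symmetric perturbations. The main difficulty is the degeneracy of the shear at the poles. We overcome it with a radius of analyticity that depends on the latitude and shrinks to zero like $t^{-1}\log t$.
\end{abstract}

\section{Introduction}
We study an ideal incompressible fluid on the unit sphere $\Sph$, which turns about its polar axis at the rate $\gamma\in\R$. Points are described by the longitude $\varphi$ and the height $z=\cos\theta$, where $\theta$ is the colatitude. The stream function $\psi$ and the absolute vorticity $\omega$ obey
\begin{equation}\label{euler}
\p_t\omega+\p_z\psi\,\p_\varphi\omega-\p_\varphi\psi\,\p_z\omega=0,\qquad \omega=\Delta\psi-2\gamma z,
\end{equation}
and the velocity has components $V_\theta=(1-z^2)^{-1/2}\p_\varphi\psi$ and $V_\varphi=(1-z^2)^{1/2}\p_z\psi$. Smooth data give unique global smooth solutions \cite{Taylor}.

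Every zonal stream function $\Psi=\Psi(z)$ is steady, and turns the parallel at height $z$ with angular velocity $\Psi'(z)$. If $\Psi''\neq0$, neighbouring parallels slide past each other. One then expects a small disturbance to be mixed until the velocity is zonal again, a process called \emph{inviscid damping}. The basic test case is the zonal Rossby--Haurwitz flow of degree two,
\[
\Psi_*=\beta Y_2^0+\frac\gamma2 z,\qquad Y_2^0=\frac14\sqrt{\frac5\pi}\,(3z^2-1),\qquad\beta\neq0,
\]
whose angular velocity is affine in $z$. Nualart \cite{Nualart} found non-trivial non-zonal steady states arbitrarily close to $\Psi_*$ in analytic norms, so damping fails there for general perturbations. His states are invariant under the rotation by $\pi$. We show that a higher symmetry restores damping, near $\Psi_*$ and near every analytic zonal flow with $\Psi''\ne0$.

A function is \emph{$m$-fold symmetric} if it is $2\pi/m$-periodic in $\varphi$. This property is preserved by \eqref{euler}. For $\lambda>0$, let $\G_\lambda$ be the space of real analytic functions with finite norm
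\[
\|F\|_\lambda^2=\sum_{n\ge0}e^{2\lambda n}\|\Pi_nF\|_{L^2(\Sph)}^2,
\]
where $\Pi_n$ projects on the spherical harmonics of degree $n$.

\begin{theorem}\label{main}
Let $\gamma\in\R$ and $\lambda>0$. Let $\Psi\in\G_\lambda$ be zonal with $\Psi''\neq0$ on $[-1,1]$, and set $\Omega=\Delta\Psi-2\gamma z$. There exist $m_0,\e_0,C>0$ with the following property. If $m\ge m_0$, $\psi_0$ is $m$-fold symmetric and $\|\psi_0-\Psi\|_\lambda=\e\le\e_0$, then there are $U_\infty\in C^2([-1,1])$ and $\omega_\infty\in C^2(\Sph)$ such that
\[
\|U_\infty-\Psi'\|_{C^2}+\|\omega_\infty-\Omega\|_{C^2}\le C\e,
\]
and the solution of \eqref{euler} with datum $\psi_0$ satisfies, at every point and for all $t\ge0$,
\begin{gather}
|V_\theta|\le\frac{C\e}{(1+t)^2},\qquad \big|V_\varphi-\sqrt{1-z^2}\,U_\infty(z)\big|\le\frac{C\e}{1+t},\label{damping}\\
\big|\omega(t,\varphi,z)-\omega_\infty(\varphi-tU_\infty(z),z)\big|\le\frac{C\e}{1+t}.\label{scattering}
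\end{gather}
\end{theorem}

Since $\Psi_*''$ is a non-zero constant, we obtain the following counterpart of the result of \cite{Nualart}.

\begin{corollary}\label{corRH}
For all $\beta\neq0$, $\gamma\in\R$ and $\lambda>0$ there is $m_0$ such that, for $m\geq m_0$, every $m$-fold symmetric solution starting close enough to $\Psi_*$ in $\G_\lambda$ satisfies \eqref{damping} and \eqref{scattering}. If such a solution is steady, a travelling wave, periodic or quasi-periodic, then it is zonal.
\end{corollary}

The relaxation of the velocity comes with a loss of enstrophy to small scales.

\begin{corollary}\label{corloss}
In the setting of Theorem \ref{main}, with $\e_0$ reduced if necessary, $\omega(t)$ converges weakly in $L^2$ to the zonal average of $\omega_\infty$. The orbit $\{\omega(t)\}_{t\ge0}$ is not precompact in $L^2$ in either of the following cases:
\begin{itemize}
\item[(i)] $\Omega'\neq0$ on $[-1,1]$ and $\psi_0$ is not zonal;
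\item[(ii)] the maximum or the minimum of $\Omega$ is not attained at a pole, and the initial vorticity is a Morse function.
\end{itemize}
\end{corollary}

For $\Psi_*$ the function $\Omega'$ is affine. Hence the hypothesis on $\Omega$ in one of the two cases holds, unless $\Omega'$ vanishes at a pole.

\subsection{Perspectives}
\subsubsection{Flat domains}
Following the work of Mouhot and Villani \cite{MV} on Landau damping, Bedrossian and Masmoudi \cite{BM} proved nonlinear inviscid damping near the Couette flow. Ionescu and Jia \cite{IJshear} and Masmoudi and Zhao \cite{MZ} treated monotone shear flows in a channel, with vorticity gradient supported away from the walls. Ionescu and Jia \cite{IJpoint} also treated the point vortex, with perturbations supported away from it. These results need Gevrey regularity because of nonlinear echoes, see \cite{DM}. Recently He, Iyer and Zhao \cite{HIZ} allowed perturbations of the Couette flow to reach the boundary. Guo and Luo \cite{GL} found a different mechanism, transport to infinity, in the infinite channel.

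In all these works the shear is non-degenerate where the vorticity varies. At the centre of a smooth vortex, or at a critical point of a shear flow, there is a linear theory \cite{BCV,BCJ,IJlin,WZZ}. Ionescu and Jia \cite{IJlin} showed that the linearized vorticity near a vortex has no uniformly smooth profile, because the centre acts like a boundary. They identified this as a new obstacle to the nonlinear problem.

\subsubsection{The sphere}
On the sphere this degeneracy is unavoidable, since every zonal flow has it at both poles. The nonlinear results near $\Psi_*$ concern Lyapunov or orbital stability \cite{CG,CWZ}, and the existence of nearby steady states \cite{Nualart}, which adapts the construction of \cite{CEW}. They do not describe the limit of a non-stationary solution. As far as we know, Theorem \ref{main} is the first nonlinear inviscid damping theorem on the sphere. Within its class of data, Corollary \ref{corloss} confirms the picture conjectured by \v Sver\'ak and Shnirelman (see \cite{DE}): orbits lose compactness, while their weak limits have compact orbits.

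\subsubsection{Contributions and main ideas}
The following heuristics motivate the proof but are not used in it. At height $z$, the shear accumulated up to time $t$ is $\tau\approx t(1-z^2)$. So there are always polar caps that have not begun to mix. They induce elsewhere a non-oscillating velocity with only polynomial decay, which prevents a uniform Gevrey bound on the sheared profile. However, in the longitudinal mode $k$ this tail has relative size $\tau^{-|k|/2}$. On the other hand, a chain of echoes starting from the mode $k$ has $|k|/m$ links, and each costs a fixed power of $\tau$. We therefore use the radius of analyticity
\[
c\,\tau^{-1}\log(1+\tau)
\]
in the Mercator variable. It gives the weight $\tau^{c|k|}$ to the resonant frequency $k\tau$. Taking $c$ small accommodates the poles, and taking $cm$ large pays for the echoes.

This radius tends to zero, and we let the highest norm grow polynomially. A fixed Sobolev norm then stays bounded by interpolation. The room so gained allows an explicit resonance weight, and a change of coordinates built from a smoothed mean flow.

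Several ingredients are borrowed. Coordinates adapted to the mean flow and time-dependent Fourier weights come from \cite{BM}, and such weights go back to Alinhac \cite{Alinhac}. We measure analyticity by generating series in the spirit of \cite{GNR,MV}. Localization in the logarithm of the distance to the centre is used in \cite{IJlin}, and discrete symmetry is used to tame a stagnation point in \cite{EJ}.

\subsection{Organization of the article}
Section \ref{sec:prelim} introduces the equations for the perturbation, the weights and the function spaces. Theorem \ref{main} is proved in Section \ref{sec:proof}. Section \ref{sec:cons} proves the corollaries and discusses the hypotheses.

\section{Preliminaries}\label{sec:prelim}
The proof has three parameters, chosen in this order: $c$ small, $m_0\geq10$ large, and $\e_0$ small. The letters $C,d$ and the symbol $\lesssim$ refer to constants that depend only on $\lambda$, $\gamma$ and bounds for $\|\Psi\|_\lambda$ and $1/|\Psi''|$. The symbol $\ls$ allows dependence on $c$ and $m_0$ as well. None of these constants depends on $m$, on time, or on the indices $j,N$ below. We write $\jb{\xi}=(1+|\xi|^2)^{1/2}$.

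\subsection{Equations for the perturbation}
We take $t=1$ as the initial time and denote the average in $\varphi$ by a bar. Let $U_0=\p_z\bar\psi_0$, and let $\Omega_0=\bar\omega_0$ be the zonal part of the initial vorticity $\omega_0$. By changing the rotating frame, rescaling time and, if necessary, reflecting in a meridian plane, we arrange that
\[
U_0(\pm1)=\pm1,\qquad U_0'\gtrsim1\quad\text{on }[-1,1].
\]
Write $\phi=\psi-\bar\psi$, $g=\omega-\Omega_0$ and $u=\p_z\bar\psi-U_0$. Let $y=\artanh z$, so that $\p_y=(1-z^2)\p_z$. Then
\begin{gather}
\p_tg+(U_0+u)\p_\varphi g+\p_z\phi\,\p_\varphi g-\p_\varphi\phi\,\p_zg=\Omega_0'\,\p_\varphi\phi,\label{eqg0}\\
(\p_y^2+\p_\varphi^2)\phi=(1-z^2)(g-\bar g),\qquad \p_z\big((1-z^2)u\big)=\bar g.\label{ell0}
\end{gather}
Averaging \eqref{eqg0} gives $\p_t\bar g=\p_z\overline{g\,\p_\varphi\phi}$, and hence
\begin{equation}\label{equ}
\p_tu=(1-z^2)^{-1}\,\overline{g\,\p_\varphi\phi}=(1-z^2)^{-2}\,\p_y\overline{\p_\varphi\phi\,\p_y\phi},\qquad u(1)=0.
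\end{equation}

A smooth $m$-fold symmetric function with zero zonal average vanishes to order $m$ at the poles. Together with \eqref{equ}, this shows that
\begin{equation}\label{qual}
g,\ \phi,\ u\ \text{ and all their $(t,\varphi,y)$-derivatives are } O(\sech^{10}y),\ \text{locally uniformly in }t.
\end{equation}
This qualitative bound makes all the norms below finite and continuous in time.

Functions in $\G_\lambda$ extend holomorphically, with a uniform bound, to a fixed complex neighbourhood of $\Sph$. Thus $U_0$ and $\Omega_0$ are holomorphic and bounded on a fixed neighbourhood of $[-1,1]$. By the Schwarz lemma at the poles,
\begin{equation}\label{data}
|g(1,\varphi,y)|\lesssim\e\sech^{10}(\Re y)\qquad\text{for }|\Im\varphi|,|\Im y|<d.
\end{equation}

\subsection{Cells and weights}
For $t\ge1$ and $w\in\R$, put
\[
v=\tanh w,\qquad P=1-v^2,\qquad \tau=tP,\qquad T=1+\tau,\qquad \kappa=T^{-1/20}.
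\]
Later $v$ will approximate the angular velocity. We consider functions of $(x,v)\in(\R/2\pi\Z)\times(-1,1)$ that are $2\pi/m$-periodic in $x$, and we also view them as functions of $(x,w)$. Set $D=\p_v-t\p_x$, so that $PD=\p_w-\tau\p_x$.

Fix $\chi\in C_c^\infty(-1,1)$ such that the functions $\chi_j=\chi(w-j)$, $j\in\Z$, add up to one. The function $F^{(j)}=(\chi_{j-1}+\chi_j+\chi_{j+1})F$ agrees with $F$ on the \emph{cell} $|w-j|\le1$. Let $\rho_j,\tau_j,T_j,\kappa_j$ be the values of $P,\tau,T,\kappa$ at $w=j$. In weights and in estimates on a given cell we often drop the index $j$.

On the cell $j$ we take the Fourier transform in $(x,v/\rho_j)$, with dual variable $\xi=(k,\zeta)\in m\Z\times\R$. On $|w-j|\le3$, the change from $w$ to $v/\rho_j$ and its inverse have derivatives of all orders bounded uniformly in $j$. The operator $\rho D$ has symbol $i(\zeta-k\tau)$. Define
\[
\Lambda=\big(m_0^2+k^2+(\zeta-k\tau)^2\big)^{1/2},\qquad \nu=|\zeta|+\rho|k|,\qquad \hat\tau=\rho(1+t),\qquad X=\frac{\nu}{m\hat\tau}.
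\]
Fix a smooth $0\le\vartheta\le1$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-\frac34,\frac34)$, and let
\[
q=\sup_{l\ge1}\Big\langle\hat\tau-\frac{\nu}{ml}\Big\rangle^{-1},\qquad
b=\sum_{l\ge1}\vartheta(X-l)\,\arsinh\Big(\hat\tau-\frac{\nu}{ml}\Big),
\]
where $l$ runs over the integers. The function $q$ measures the closeness to a resonance, and $b$ is a sawtooth primitive of it.

\begin{lemma}\label{ghost}
The following hold with an absolute constant $C_0$.
\begin{itemize}
\item[(a)] $\frac1{2T}\le q\le1$, $\ |k|\le q\Lambda$ and $|b|\le2\log(4T)$.
\item[(b)] $|b(\xi)-b(\xi')|+|\log q(\xi)-\log q(\xi')|\le C_0\log(1+|\xi-\xi'|/m)$, and $|\nabla_\xi b|\le C_0(1+t)/\jb\xi$.
\item[(c)] For fixed $(k,\eta)$, the numbers $b_j(k,\rho_j\eta)$ and $\log q_j(k,\rho_j\eta)$ change by at most $C_0$ when $j$ is replaced by $j+1$.
\item[(d)] $\displaystyle\rho^{-1}\p_tb\ge\frac q2-\frac{C_0}T-C_0\min\Big\{1,\frac{\nu\log(2T)}{mT^2}\Big\}$.
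\end{itemize}
\end{lemma}

\begin{proof}
At most two terms of $b$ are non-zero. In each of them $l/4\le X\le2l$, and the argument $\hat\tau(1-X/l)$ of $\arsinh$ has modulus at most $\hat\tau/l$. Hence $|b|\le2\log(1+2\hat\tau)$, and $\hat\tau\le2\tau$. Letting $l\to\infty$ gives $q\ge\jb{\hat\tau}^{-1}$. For $k\neq0$, the choice $ml=|k|$ gives $q\ge\jb{\tau-|\zeta/k|}^{-1}\ge|k|/\Lambda$. This proves (a).

For (b), let $\delta=|\nu-\nu'|/m$. The function $1/q\ge1$ is $1/m$-Lipschitz in $\nu$, which settles $q$. If $\delta\ge\hat\tau$, the claim for $b$ follows from $|b|\le2\log(1+2\hat\tau)$. If $\delta<\hat\tau$, then $|X-X'|=\delta/\hat\tau<1$, and a bounded number of terms is involved. In each, $\arsinh$ changes by at most $2\log(1+\delta)$. The change of $\vartheta$ contributes at most $C(\delta/\hat\tau)\log(1+4\hat\tau)$, which is at most $C\log(1+4\delta)$ by concavity. Moreover, each term has $\nu$-derivative at most $C/(ml)\le C\min\{1,\hat\tau/\nu\}$, and $\nu\ge\rho|\xi|$.

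In (c), both $\nu$ and $\hat\tau$ are multiplied by $\rho_{j+1}/\rho_j$, and $X$ is unchanged. The claim follows.

Finally,
\[
\rho^{-1}\p_tb=\sum_l\frac{\vartheta(X-l)}{\jb{\hat\tau(1-X/l)}}-\frac X{\hat\tau}\sum_l\vartheta'(X-l)\arsinh\big(\hat\tau(1-X/l)\big).
\]
If $X\ge\frac12$, a positive integer $l_0$ nearest to $X$ satisfies $|1-X/l_0|\le2|1-X/l|$ for all $l\geq1$, so the first sum is at least $q/2$. If $X<\frac12$, then $q\le C/T$. The last term is bounded by $C\min\{1,X\hat\tau^{-1}\log(1+2\hat\tau)\}$. We conclude by noting that $T\le2$ if $\hat\tau\le1$, while $\hat\tau\approx T$ otherwise.
\end{proof}

We now fix absolute integers $L,p_0,n_0,s,\sigma$ such that
\begin{gather*}
L\ge4C_0+18,\qquad p_0\ge5C_0+5,\qquad \frac{n_0}2\ge2L+10+\frac{p_0+2+n_0}{20},\\
s=p_0+2n_0+12,\qquad\sigma=20s+760L.
\end{gather*}
The low weight $G$ and the high weights $B,A$ are
\[
G=\rho^{-2}\jb{\xi/m_0}^s,\qquad B=\rho^{-2}T^{-L}e^{-4b}\jb{\kappa\xi/m_0}^\sigma,\qquad A=B\big(1+T^2/\Lambda^2\big)^{1/2}.
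\]
We have $\rho^{-1}|\p_t\log(T/\Lambda)|\le1/T+|k|/\Lambda\le1/T+q$, and $\kappa$ decreases in time. Thus Lemma \ref{ghost} gives
\begin{gather}
T^{-2L}\lesssim\frac{\rho^2B}{\jb{\kappa\xi/m_0}^\sigma}\lesssim T^{-10},\label{Bsize}\\
\rho^{-1}\p_t\log A\le-q+4C_0\min\Big\{1,\frac{\nu\log(2T)}{mT^2}\Big\}.\label{Adot}
\end{gather}

\subsection{Function spaces}
For a family of weights $M=(M_j(\xi))_{j\in\Z}$, set
\[
\|F\|_{M,j}=\|M_j\widehat F\|_{L^2},\qquad [F]_{M,j}=\|\chi_jF\|_{M,j},\qquad [F]^*_{M,j}=\sum_{|j'-j|\le1}[F]_{M,j'}.
\]
We call $M$ \emph{admissible of order $p$} if $M_j(k,\rho_j\eta)\approx M_{j+1}(k,\rho_{j+1}\eta)$ and
\begin{equation}\label{adm}
\frac{M_j(k,\zeta)}{M_j(k,\zeta')}\le\Big(1+\frac{|\zeta-\zeta'|}{m_0}\Big)^p\Big(1+\frac{\kappa_j|\zeta-\zeta'|}{m_0}\Big)^\sigma.
\end{equation}
The first condition gives $\|F^{(j)}\|_{M,j}\lesssim[F]^*_{M,j}$, and it also holds for $|\xi|$ and $\nu$. The weight $G$ is admissible of order $s$. By Lemma \ref{ghost}, $A$ and $B$ are admissible of order $p_0$. They remain so after multiplication by $q^{\pm1/2}$, by $\Lambda^i$ with $|i|\le2$, and by powers of $\rho$ and $T$.

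Analyticity is measured with the commuting vector fields
\[
Z_1=h\,\p_v=H\p_w,\qquad Z_2=c\,t^{-1/2}\p_x,\qquad\text{where}\quad h=\frac ct\log(1+\tau),\quad H=\frac hP\approx\frac{c\log(2T)}T.
\]
Given an integer $N$, the \emph{jet} of $F$ is
\[
\bF=\Jet F=(F_\alpha)_{\alpha\in\mathbb N^2,\,|\alpha|\le N},\qquad F_\alpha=\frac1{\alpha!}Z_1^{\alpha_1}Z_2^{\alpha_2}F.
\]
By the Leibniz rule, $\Jet(FF')=\Jet F*\Jet F'$, where $*$ is convolution in $\alpha$. The norms above are extended to jets as $\ell^2$ sums over $\alpha$.

A \emph{size} $\sz$ is a positive constant times a product of powers of $P$, $T$ and $\log(2T)$, and $\sz_j$ is its value at $w=j$. We write $f\in\Co^p(\sz)$ if $f(t,w)$ is holomorphic in the region $|\Im w|<d\,\kappa(t,\Re w)$ and satisfies there $|\p_w^if|\lesssim\sz(t,\Re w)$ for $i\le p$. For $|\Im w|<\frac12$ we have $|\arg P|<1$. Hence $P$, $h$, $H$ and their reciprocals belong to every $\Co^p$, with their natural sizes.

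An \emph{array} of order $p$ and size $\sz$ is a sequence $\mathbf f=(f_n)_{n\geq0}$ of functions of $(t,w)$, placed at the indices $(n,0)$, such that
\[
|\p_w^if_n|\le C_i\,(Cc)^n\,\sz\,\kappa^{-(i-p)_+}\qquad\text{for all }i,n.
\]
It is \emph{small} if $f_0=0$. Arrays are stable under convolution, and $\p_w$ lowers the order by one.

\begin{lemma}\label{mult}
\begin{itemize}
\item[(i)] If $f\in\Co^p(\sz)$, then $\Jet f$ is an array of order $p$ and size $\sz$.
\item[(ii)] Let $M$ be admissible of order $p$, let $\mathbf f$ be an array of order $p+2$ and size $\sz$, and let $\tilde\chi_j=\tilde\chi(w-j)$ for a fixed $\tilde\chi\in C_c^\infty(-3,3)$. Then
\[
\|\tilde\chi_jf_nF\|_{M,j}\lesssim(Cc)^n\sz_j\|F\|_{M,j},\qquad
\big\|[M_j,\tilde\chi_jf_0]F\big\|_{L^2}\lesssim m_0^{-1}\sz_j\|F\|_{M,j},
\]
where $M_j$ acts as a Fourier multiplier. Consequently $[\mathbf f*\bF]_{M,j}\lesssim\sz_j[\bF]_{M,j}$, with an additional factor $c$ if $\mathbf f$ is small.
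\item[(iii)] There are small arrays $\bR_1,\bR_2$, of size $1$ and of every order, such that
\begin{equation}\label{commD}
\Jet(PDF)=PD\bF+\bR_1*PD\bF+\bR_2*\p_x\bF.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) Cauchy's estimates give $|\p_w^if|\le C_i\sz\kappa^{-(i-p)_+}$ in a region of half the width. Since $|H|\lesssim c\kappa$, the flow $\Phi_\varsigma$ of $H\p_w$ keeps real points in that region for complex times $|\varsigma|\le1/(Cc)$. It is holomorphic in $w$ on discs of fixed radius, so its $w$-derivatives are bounded. The functions $f_n$ are the Taylor coefficients of $f\circ\Phi_\varsigma$ in $\varsigma$, and Cauchy's estimates in $\varsigma$ prove the claim.

(ii) By \eqref{adm}, both $M(k,\zeta)/M(k,\zeta')$ and $m_0|M(k,\zeta)/M(k,\zeta')-1|$ are bounded by $C\jb{\zeta-\zeta'}^{p+1}\jb{\kappa(\zeta-\zeta')}^\sigma$. By Cauchy--Schwarz, the Fourier transform of $\tilde\chi_jf_n$ has $L^1$ norm $\lesssim(Cc)^n\sz_j$ against this weight. Apply Young's inequality, first in $\zeta$ and then in $\alpha$.

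(iii) We have $PD=H^{-1}(Z_1-th\,\p_x)$, and $Z_1$ commutes with $\Jet$. Let $\boldsymbol\ell$ be $\Jet(th)$ with its zeroth component removed. Then \eqref{commD} holds with $\bR_1=H\Jet(H^{-1})-\Jet1$ and $\bR_2=-\Jet(H^{-1})*\boldsymbol\ell$. For $n\ge1$ we have $\ell_n=n^{-1}\big(H\p_w(th)\big)_{n-1}$. Since $\p_w(th)=c\,\p_w\tau/(1+\tau)\in\Co^p(c)$, the array $\boldsymbol\ell$ is small and of size $H$.
\end{proof}

In products, the factor of lower frequency is measured by
\[
|\bF|_j=\sum_{|\alpha|\le N}\|\chi_jF_\alpha\|_{H^{p_0+2}}.
\]
Because the radius of analyticity shrinks, this norm is controlled by finitely many derivatives, up to a rapidly decaying error.

\begin{lemma}\label{lowjet}
$|\bF|_j\ls\|F^{(j)}\|_{H^{s-10}}+\rho_j^2T_j^{-10}[\bF]^*_{B,j}$.
\end{lemma}

\begin{proof}
The terms with $|\alpha|<2n_0$ are bounded by the first norm. If $|\alpha|\ge2n_0$, subtract $n_0$ from a largest entry $\alpha_i$ to obtain an index $\mu$. Then $F_\alpha=\frac{\mu!}{\alpha!}Z_i^{n_0}F_\mu$, with $\mu!/\alpha!\lesssim|\alpha|^{-2}$. On the cell, the coefficients of $Z_1,Z_2$ and all their derivatives are $O(T^{-1/2})$. By \eqref{Bsize} and the choice of $n_0$,
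\[
\|\chi_jF_\alpha\|_{H^{p_0+2}}\ls|\alpha|^{-2}\,T^{-n_0/2}\,\rho^2T^{2L}\kappa^{-(p_0+2+n_0)}[F_\mu]^*_{B,j}\le|\alpha|^{-2}\rho^2T^{-10}[F_\mu]^*_{B,j}.
\]
Each $\mu$ occurs at most twice, so Cauchy--Schwarz in $\alpha$ finishes the proof.
\end{proof}

\section{Inviscid damping near monotone zonal flows}\label{sec:proof}
This section proves Theorem \ref{main} by a continuity argument. We state it as Proposition \ref{boot}, establish that proposition in Sections \ref{sec:ell}--\ref{sec:energy}, and conclude in Section \ref{sec:end}.

\subsection{Setup of the argument}
Let $\mathcal K$ be the kernel on $\R$ with Fourier transform $1-(1-e^{-\eta^2})^{s+30}$, and let $\mathcal K_\kappa=\kappa^{-1}\mathcal K(\cdot/\kappa)$. It is a finite combination of Gaussians. It has integral one, and its moments of orders $1,\dots,s+30$ vanish. For functions of $y$, define
\[
S_tf=\sum_j\mathcal K_{\kappa_j(t)}*\big(\chi(\cdot-j)f\big),
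\]
with convolution in $y$. We use the coordinates
\[
v=U_0+S_tu,\qquad w=\artanh v,\qquad x=\varphi-tv,
\]
and set
\[
W=u-S_tu,\qquad J=\p_zv,\qquad E=\frac{1-z^2}P,\qquad a=\p_yw=EJ.
\]
The symbol $v_t$ denotes the time derivative of $v$ at fixed $z$. From now on, $g$ and $\phi$ are functions of $(t,x,v)$. Since $\p_z=JD$, equations \eqref{eqg0} and \eqref{ell0} become
\begin{gather}
\p_tg+\mathcal Vg=\Omega_0'\,\p_x\phi,\qquad \mathcal V=v_tD+W\p_x+J\{\phi,\cdot\},\label{eqg}\\
(aPD)^2\phi+\p_x^2\phi=EP(g-\bar g),\qquad \p_wu=a^{-1}\bar g-u\,\p_w\log(EP),\label{ell}
\end{gather}
where $\{\phi,g\}=\p_v\phi\,\p_xg-\p_x\phi\,\p_vg$. The energy is
\[
\En=\sum_j[\bg]_{A,j}^2.
\]

At $t=1$ we have $v=U_0$. By \eqref{data} and the argument of Lemma \ref{mult}(i), $\|\chi_jg_\alpha(1)\|_{H^\sigma}\lesssim(Cc)^{|\alpha|}\e\rho_j^5$. After multiplying $\e$ by a constant, we may therefore assume that $\En(1)\le\e^2$ for all $N$, and that $\sup_j[g(1)]_{G,j}\le\e$.

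\begin{proposition}\label{boot}
The parameters $c,m_0,\e_0$ can be chosen so that the following holds. For every $t_*>1$ there is $N$ such that, if
\begin{equation}\label{H}
\max_{i\le s+30}|\p_y^iu|\le\e\sech^6y,\qquad\sup_j\,[g]_{G,j}\le4\e,\qquad\En\le4\e^2
\end{equation}
on an interval $[1,t_1]\subset[1,t_*]$, then the same bounds hold there with their right-hand sides halved.
\end{proposition}

The first bound in \eqref{H} ensures that the coordinates are well defined, as we show next. We assume \eqref{H} until the end of Section \ref{sec:energy}.

\subsection{The coordinates and the elliptic estimate}\label{sec:ell}
Suppose that $|\p_y^if|\le\sz$ for all $i\le r$, where $r\le s+30$. Then, with $y$ in place of $w$ in the definitions of sizes and of $\Co^p$, we have for $i\le r$
\begin{equation}\label{smooth}
S_tf\in\Co^r(\sz),\qquad|\p_y^i(f-S_tf)|\lesssim\kappa^{r-i}\sz,\qquad(\p_tS_t)f\in\Co^i\big(PT^{-1}\kappa^{r-i}\sz\big).
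\end{equation}
Indeed, for the terms of $S_t$ with $|j-\Re y|\le3$, this follows from Taylor's formula and the vanishing moments. Here we use $|\Im y|\lesssim\kappa_j$ and $|\p_t\kappa_j|\le\kappa_j\rho_j/T_j$. The other terms carry a factor $\exp(-|j-\Re y|^2/(C\kappa_j^2))$, while sizes vary at most exponentially in $j$.

\begin{lemma}\label{coord}
The map $y\mapsto w$ is a diffeomorphism of $\R$ with $|w-y|\lesssim1$. The functions $a^{\pm1}$, $E^{\pm1}$, $J^{\pm1}$ and $\Omega_0'$ belong to $\Co^{s+20}(1)$. Moreover $S_tu\in\Co^{s+20}(\e P^3)$, and
\begin{equation}\label{Wlow}
|\p_w^iW|\lesssim\e P^3\kappa^{s+30-i}\qquad(i\le s).
\end{equation}
\end{lemma}

\begin{proof}
Let $w_0(y)=\artanh U_0(\tanh y)$. The functions $(1\pm U_0)/(1\pm z)$ and $U_0'$ are holomorphic near $[-1,1]$ and positive on it. Hence $w_0-y$ is holomorphic and bounded in a fixed strip, and $w_0'\approx1$ on $\R$. By \eqref{smooth} and \eqref{H},
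\[
w-w_0=\frac12\log\Big(1+\frac{S_tu}{1+U_0}\Big)-\frac12\log\Big(1-\frac{S_tu}{1-U_0}\Big)\in\Co^{s+30}(\e)
\]
as a function of $y$. So $w$ is a diffeomorphism. By the inverse function theorem, $y-w\in\Co^{s+30}(1)$ as a function of $w$, after reducing $d$. In particular, sizes evaluated at $y$ and at $w$ are comparable. The remaining claims follow from the chain rule, the identity $E=\cosh^2w/\cosh^2y$, and \eqref{smooth}.
\end{proof}

\begin{lemma}\label{elliptic}
Let $M$ be admissible of order at most $s$, and suppose that $I_j=[\bphi]_{\Lambda^2M/\rho,j}$ is square summable. If $c$ is small and $m_0$ is large, then
\[
\sum_jI_j^2\lesssim\sum_j[\bg]^2_{M,j},\qquad\sup_jI_j\lesssim\sup_j\,[\bg]_{M,j}.
\]
The same holds with $\phi,g$ in place of their jets.
\end{lemma}

The summability assumption follows from \eqref{qual} for all the weights that we use.

\begin{proof}
Apply $\Jet$ to the first equation in \eqref{ell}, use \eqref{commD} twice, and multiply by $\chi_j$. We obtain
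\[
\big(\tilde a^2(\rho D)^2+\p_x^2\big)(\chi_j\bphi)=\chi_j\Jet(EP)*(\bg-\bar\bg)+\mathcal R_2+\mathcal R_1.
\]
Here $\tilde a\approx1$ is a real function that equals $aP/\rho_j$ on the cell and equals $1$ for $|w-j|\geq2$. The term $\mathcal R_2$ is a sum of small arrays of size $1$, cut off to the cell, acting on second-order monomials in $(\rho D,\p_x)$ applied to $\bphi^{(j)}$. The term $\mathcal R_1$ has the same form, with arrays of size $1$ and monomials of order at most one. Since $\Lambda\ge m_0$, Lemma \ref{mult} gives
\[
\|\mathcal R_2+\mathcal R_1\|_{M,j}\lesssim(c+m_0^{-1})[\bphi]^*_{\Lambda^2M,j}.
\]
For any $F$ with zero average in $x$, whose frequencies therefore satisfy $|k|\ge m_0$,
\[
\|\tilde a(\rho D)^2F+\tilde a^{-1}\p_x^2F\|_{L^2}^2=\|\tilde a(\rho D)^2F\|_{L^2}^2+\|\tilde a^{-1}\p_x^2F\|_{L^2}^2+2\|\rho D\p_xF\|_{L^2}^2\gtrsim\|\Lambda^2\widehat F\|_{L^2}^2.
\]
We take $F=M_j(\chi_j\bphi)$ and bound $[M_j,\tilde a^2]$ by Lemma \ref{mult}(ii). The result is
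\[
I_j\le C[\bg]_{M,j}+C(c+m_0^{-1})(I_{j-1}+I_j+I_{j+1}).
\]
Both claims follow once $C(c+m_0^{-1})\le\frac16$. The scalar statement is the case $N=0$.
\end{proof}

\subsection{Low-order estimates}\label{sec:low}
Write $\|F\|_{r,j}=[F]_{\jb{\xi/m_0}^r,j}$, and let $G'=G\jb{T^{-1/19}\xi/m_0}^{36}$. This weight is admissible of order $s$. We claim that $G'\lesssim G+B$. This is clear if $\jb{\xi/m_0}\le T^{1/19}$. Otherwise, since $(\sigma-s)/19=2L+\sigma/20$, \eqref{Bsize} gives
\[
\rho^2G'\lesssim T^{-(\sigma-s)/19}\jb{\xi/m_0}^\sigma\le T^{-2L}\jb{\kappa\xi/m_0}^\sigma\lesssim\rho^2B.
\]
Thus $\sup_j[g]_{G',j}\lesssim\e$. For $k\ne0$ we have $T\lesssim\jb{\tau-\zeta/k}\jb{\zeta/k}$, and therefore $|k|T\lesssim\Lambda\jb{\xi/m_0}$. Lemma \ref{elliptic} now yields
\begin{equation}\label{low}
\|g\|_{s+i,j}\lesssim\e\rho^2T^{i/19},\qquad\|\p_x^2\phi\|_{s+i-2,j}\lesssim\e\rho^3T^{-2+i/19}\qquad(0\le i\le36).
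\end{equation}
By Sobolev embedding,
\begin{equation}\label{phipt}
|\p_{x,w}^\mu\phi|\ls\e P^3T^{-2+(|\mu|+4-s)_+/19}\qquad(|\mu|\le s+32).
\end{equation}

\emph{The mean flow.} In \eqref{equ}, the derivative $\p_y\phi$ equals $a(\p_w\phi-\tau\p_x\phi)$. The zonal average is a function of $w$ alone, on which $\p_y$ acts as $a\p_w$. We apply the Leibniz rule, using \eqref{phipt} and $|\p_w^ia|\lesssim T^{(i-s)_+/20}$. This gives
\begin{equation}\label{udot}
|\p_y^i\p_tu|\ls\e^2P^4T^{-3+(i+6-s)_+/19}\qquad(i\le s+30),
\end{equation}
where $\p_t$ is taken at fixed $y$. The exponent of $T$ is at most $-21/19$, and $\int_1^\infty PT^{-21/19}\,dt\le19/2$. Hence $|\p_y^iu|\ls\e^2\sech^6y$, which improves the first bound in \eqref{H}. Since $v_t=S_t\p_tu+(\p_tS_t)u$ and $\kappa^{40}=T^{-2}$, it also follows from \eqref{smooth} and \eqref{udot} that
\begin{equation}\label{vt}
v_t\in\Co^{s-10}(\e P^4T^{-3}).
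\end{equation}

\emph{The vorticity.} We estimate each term of \eqref{eqg} with the weight $G$. Since $\phi$ has only frequencies $|k|\ge m_0$, Lemma \ref{mult} and \eqref{low} give
\[
[\Omega_0'\p_x\phi]_{G,j}\lesssim m_0^{-1}\rho^{-2}\|\p_x^2\phi\|_{s,j}\lesssim m_0^{-1}\e\rho T^{-2+2/19}.
\]
By \eqref{Wlow}, \eqref{vt} and Cauchy's estimates, the first $s$ derivatives of $W$ and of $Tv_t/P$ are $O(\e P^3T^{-3/2})$. The bracket satisfies
\[
\|J\{\phi,g\}\|_{s,j}\ls\rho^{-1}\|\phi^{(j)}\|_{H^{s+1}}\|g^{(j)}\|_{H^{s+1}}\ls\e^2\rho^4T^{-2+4/19}.
\]
Altogether, $[\mathcal Vg]_{G,j}\ls\e^2\rho T^{-4/3}$. Integrating in time,
\[
[g(t)]_{G,j}\le\e+Cm_0^{-1}\e+C(c,m_0)\e^2\le2\e.
\]
This improves the second bound in \eqref{H}.

\subsection{Bounds on the jets}
Define the dissipation $\Di=\Di_1+\Di_2$ by
\[
\Di_1=\sum_j\rho_j[\bg]^2_{q^{1/2}A,j},\qquad\Di_2=\sum_j\frac{\rho_j}{T_j}\sum_\alpha|\alpha|\,[g_\alpha]^2_{A,j}.
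\]
Lemma \ref{elliptic} with $M=\rho^{1/2}q^{1/2}A$ gives
\begin{equation}\label{phiD}
\sum_j\rho_j[\bphi]^2_{q^{1/2}A\Lambda^2/\rho,j}\lesssim\Di_1.
\end{equation}

\begin{lemma}\label{jets}
We have
\begin{gather}
|\bg|_j\ls\e\rho_j^2,\qquad|\bphi|_j\ls\e\rho_j^3T_j^{-2},\qquad|\bW|_j\ls\e\rho_j^2T_j^{-2},\label{jetlow}\\
\sum_j\rho_j^3[\bW]^2_{Tq^{1/2}B,j}\ls\Di_1+\e^2t^{-2}.\label{WD}
\end{gather}
\end{lemma}

\begin{proof}
The bounds on $\bg$ and $\bphi$ follow from Lemma \ref{lowjet}, \eqref{low}, \eqref{H} and Lemma \ref{elliptic} with $M=A$.

By \eqref{commD}, the second equation in \eqref{ell} gives
\begin{equation}\label{ujet}
\p_w\bu+\bR_1*\p_w\bu=\Jet(a^{-1})*\bar\bg-\Jet(\p_w\log(EP))*\bu.
\end{equation}
Thus $|\p_w\bu|\lesssim|\bar\bg|+|\bu|$ pointwise, in the $\ell^2$ norm over $\alpha$. Also $u_n=n^{-1}H\p_wu_{n-1}$ for $n\geq1$, so $|\bu|\le|u|+Cc|\p_w\bu|$. For small $c$ we conclude that $|\bu|\lesssim|u|+|\bar\bg|\ls\e P^2$.

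Let $M$ be either $TB$ or $\rho^{3/2}Tq^{1/2}B$. For $k=0$ and $|\zeta|\ge m_0$ we have $\Lambda\le2|\zeta|$. Splitting the frequencies at $|\zeta|=m_0$, and using \eqref{ujet} and Lemma \ref{mult}, we get
\[
[\bu]_{M,j}\le C[\bg]_{M/\Lambda,j}+Cm_0^{-1}[\bu]^*_{M,j}+\|\chi_j\bu\|_{L^2}\sup_{|\zeta|\le m_0}M_j(0,\zeta).
\]
The middle term is absorbed as in Lemma \ref{elliptic}, and $TB/\Lambda\le A$. By \eqref{Bsize}, the last term is $\ls\e T^{-9}$ for the first choice of $M$, and $\ls\e\rho^{3/2}T^{-9}$ for the second. The same two bounds hold for $[\Jet(S_tu)]_{M,j}$, by Lemmas \ref{coord} and \ref{mult}(i).

The first choice of $M$ therefore gives $\sup_j[\bW]_{TB,j}\ls\e$. With Lemma \ref{lowjet} and \eqref{Wlow}, this proves the last bound in \eqref{jetlow}. The second choice gives \eqref{WD}, because $\sum_j\rho_j^3T_j^{-2}\lesssim t^{-2}$.
\end{proof}

The next lemma expresses that the dissipation absorbs the loss of one derivative.

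\begin{lemma}\label{shift}
Let $\mathsf c_{\alpha,j}\ge0$ satisfy $\sum_\alpha\mathsf c_{\alpha,j}\le1$ for each $j$. Then
\begin{equation}\label{loss}
\sum_j\frac{\rho_j\log(2T_j)}{T_j^2}\sum_{|\alpha|\le N}\ \sum_{\mu\le\alpha,\ |\mu|<N}\mathsf c_{\alpha-\mu,j}\,[g_\alpha]_{A,j}\,[g_\mu]^*_{\nu A,j}\lesssim\frac{\Di}c.
\end{equation}
Moreover,
\begin{equation}\label{top}
\sum_j\rho_j\sum_{|\alpha|=N}[g_\alpha]_{A,j}^2\le\frac{1+t_*}N\,\Di.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathsf e_1,\mathsf e_2$ be the unit multi-indices, so that $Z_ig_\mu=(\mu_i+1)g_{\mu+\mathsf e_i}$. We have $\rho\p_v=(\rho/h)Z_1$ and $\rho\p_x=c^{-1}\rho t^{1/2}Z_2$, with $\rho t^{1/2}\le T^{1/2}$. For $|\mu|<N$, Lemma \ref{mult} therefore gives
\[
[g_\mu]_{\nu A,j}\lesssim\frac{T}{c\log(2T)}\Big((1+|\mu|)\sum_{i=1,2}[g_{\mu+\mathsf e_i}]_{A,j}+[g_\mu]^*_{A,j}\Big).
\]
Use $1+|\mu|\le(1+|\alpha|)^{1/2}(1+|\mu|)^{1/2}$ and Young's inequality. The left-hand side of \eqref{loss} is then bounded by $Cc^{-1}\sum_{j,\alpha}\rho_jT_j^{-1}(1+|\alpha|)[g_\alpha]_{A,j}^2$. This is $\lesssim\Di/c$, since $q\ge1/(2T)$. Finally, \eqref{top} follows from $T_j\le1+t_*$.
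\end{proof}

\subsection{The energy estimate}\label{sec:energy}
Let $\Gamma=\p_th/h$. Then $[\p_t,Z_1]=\Gamma Z_1$, and so $[\p_t,Z_1^n]=\sum_{i\geq0}\binom n{i+1}(Z_1^i\Gamma)Z_1^{n-i}$. With \eqref{eqg}, and writing $\Gamma_i=Z_1^i\Gamma/i!$, we find
\begin{equation}\label{eqjet}
\p_tg_\alpha=\Big(\alpha_1\Gamma-\frac{\alpha_2}{2t}\Big)g_\alpha+\sum_{1\le i<\alpha_1}\frac{\alpha_1-i}{i+1}\,\Gamma_i\,g_{\alpha-i\mathsf e_1}+(\Omega_0'\p_x\phi)_\alpha-(\mathcal Vg)_\alpha.
\end{equation}
We estimate the contributions to $\frac12\frac d{dt}\En$ in five steps. The letter $C_{t_*}$ denotes a constant that may depend on $t_*$, on the parameters and on the solution, but not on $N$.

\medskip\noindent\emph{Step 1: the derivative of the weight.}
We use \eqref{Adot}. For $|\alpha|<N$ we take the second entry of the minimum, and apply Cauchy--Schwarz and \eqref{loss} with $\mu=\alpha$. For $|\alpha|=N$ we take the first entry and apply \eqref{top}. The contribution is at most
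\[
-\Di_1+\frac C{cm_0}\Di+\frac{C_{t_*}}N\Di.
\]

\noindent\emph{Step 2: the shrinking radius.}
A direct computation gives
\[
\Gamma=-\frac1t\Big(1-\frac{\tau}{(1+\tau)\log(1+\tau)}\Big).
\]
The expression in parentheses is comparable to $\tau/(1+\tau)$. Thus $-\Gamma\approx P/T$, and $\Gamma\in\Co^p(P/T)$ for every $p$. Also $1/t\ge\rho_j/T_j$.

On the cell $j$, replace $\Gamma$ by an extension that is comparable to $-\rho_j/T_j$ everywhere and is constant for $|w-j|\geq2$. Commuting it with $A_j$ costs a factor $m_0^{-1}$, by Lemma \ref{mult}(ii). In the sum over $i$ in \eqref{eqjet}, multiplication by $\Gamma_i$ has norm $\lesssim(Cc)^i\rho/T$, and $\alpha_1-i\le|\alpha|^{1/2}|\alpha-i\mathsf e_1|^{1/2}$. Hence the first two terms of \eqref{eqjet} contribute at most
\[
-c_1\Di_2+C(c+m_0^{-1})\Di_2,
\]
where $c_1\in(0,1)$ is an absolute constant.

\medskip\noindent\emph{Step 3: the linear nonlocal term.}
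We have $|k|q^{-1/2}\le q^{1/2}\Lambda\le q^{1/2}\Lambda^2/m_0$. By Lemma \ref{mult} and \eqref{phiD}, the contribution is at most
\[
\sum_j[\Jet(\Omega_0'\p_x\phi)]_{q^{-1/2}A,j}\,[\bg]_{q^{1/2}A,j}\lesssim m_0^{-1}\Di_1.
\]

\noindent\emph{Step 4: transport of the last components.}
For $|\alpha|=N$, the only part of $(\mathcal Vg)_\alpha$ that involves a component of $\bg$ of order $N$ is $\mathcal Vg_\alpha$. By \eqref{qual}, Lemma \ref{coord} and \eqref{vt}, $\mathcal V$ is a real vector field whose coefficients in the variables of the cell $j$ are $O(C_{t_*}\rho_j)$, together with any fixed number of derivatives.

Up to constants $C_{t_*}$, the weight $A_j$ is comparable to $\rho_j^{-2}\jb\xi^\sigma$. Also $|\nabla_\xi\log A_j|\le C_{t_*}/\jb\xi$, by Lemma \ref{ghost}(b). Therefore
\[
|A_j(\xi)-A_j(\xi')|\,|\xi'|\le C_{t_*}A_j(\xi')\jb{\xi-\xi'}^{\sigma+1}.
\]
We commute $\mathcal V$ with $\chi_j$ and $A_j$, and integrate by parts. The contribution of $\mathcal Vg_\alpha$ on the cell $j$ is then at most $C_{t_*}\rho_j([g_\alpha]^*_{A,j})^2$. By \eqref{top}, the total is at most $C_{t_*}N^{-1}\Di$.

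\medskip\noindent\emph{Step 5: the remaining nonlinear terms.}
Let $\mathcal N$ be $\Jet(\mathcal Vg)$ without the terms of Step 4. It involves only components $g_\mu$ with $|\mu|<N$. We claim that on each cell $\mathcal N=\mathcal N'+\mathcal N''$, where
\begin{align}
[\mathcal N']_{q^{-1/2}A,j}&\ls\e\rho^2\Big([\bg]^*_{q^{1/2}A,j}+[\bphi]^*_{q^{1/2}A\Lambda^2/\rho,j}+[\bW]^*_{Tq^{1/2}B,j}\Big),\label{N1}\\
[\mathcal N''_\alpha]_{A,j}&\ls\e\rho^2T^{-2}\sum_{\mu\le\alpha,\ |\mu|<N}\mathsf c_{\alpha-\mu,j}\,[g_\mu]^*_{|\xi|A,j},\label{N2}
\end{align}
with $\mathsf c_{\alpha,j}$ as in Lemma \ref{shift}.

The term $v_tDg=(v_t/P)PDg$ is of type \eqref{N2}. This follows from \eqref{commD}, \eqref{vt}, Lemma \ref{mult} and $|\zeta-k\tau|\le T|\xi|$.

For the bracket, the identity $h\{\phi,g\}=Z_1\phi\,\p_xg-\p_x\phi\,Z_1g$ gives
\[
\Jet(J\{\phi,g\})=\big(h\,\Jet(J/h)\big)*\Big(\sum_{\mu\le\alpha}\{\phi_{\alpha-\mu},g_\mu\}\Big)_\alpha.
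\]
The first factor is an array of size $1$. By Lemma \ref{mult}, it and the cutoff $\chi_j$ preserve \eqref{N1} and \eqref{N2}. It therefore suffices to treat the products $\{\phi^{(j)}_{\alpha-\mu},g^{(j)}_\mu\}$ and $W^{(j)}_{\alpha-\mu}\p_xg^{(j)}_\mu$.

Let $\xi_1$ and $\xi_2$ be the frequencies of the two factors, and let $\xi=\xi_1+\xi_2$. In the rest of this step, the subscripts $1,2$ indicate evaluation at $\xi_1,\xi_2$. The symbol of the bracket has modulus $\rho^{-1}\Theta$, where
\[
\Theta=|k_1\zeta_2-k_2\zeta_1|=|k_1(\zeta-k\tau)-k(\zeta_1-k_1\tau)|.
\]
The two expressions give $\Theta\le|\xi_1||\xi_2|$ and $\Theta\le|k_1|\Lambda+|k|\Lambda_1$. For the product with $W$, the symbol has modulus $|k_2|=|k|$. Using $|k|\le q\Lambda$, we obtain
\begin{equation}\label{sym}
A\Theta\le B\big(|\xi_1||\xi_2|+T|k_1|+Tq\Lambda_1\big),\qquad A|k|\le B\big(|k_2|+Tq\big).
\end{equation}

Suppose first that $|\xi_1|\ge|\xi_2|$. By Lemma \ref{ghost}(b), $B\lesssim B_1\jb{\xi_2}^{4C_0}$, and $q/q_1$ and $q_1/q$ are $\lesssim\jb{\xi_2}^{C_0}$. By Lemma \ref{ghost}(a), $1\le2Tq_1$, $|k_1|\le q_1\Lambda_1$ and $|\xi_1|\le\Lambda_1+\tau|k_1|\le3Tq_1\Lambda_1$. Since $TB\Lambda\le A\Lambda^2$, \eqref{sym} gives
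\[
A\Theta\lesssim\jb{\xi_2}^{p_0}q^{1/2}\,(q^{1/2}A\Lambda^2)_1,\qquad A|k|\lesssim\jb{\xi_2}^{p_0}q^{1/2}\,(Tq^{1/2}B)_1.
\]

Suppose next that $|\xi_1|<|\xi_2|$. Now we compare $B,q$ with $B_2,q_2$, and use $\Lambda_1\ls T\jb{\xi_1}$ and $1\le2Tq$. Then \eqref{sym} gives
\[
A\Theta+A|k|\ls\jb{\xi_1}^{p_0}\Big(T^2q^{1/2}\,(q^{1/2}A)_2+(|\xi|A)_2\Big).
\]

Split each symbol in proportion to the terms in these bounds. The part corresponding to $(|\xi|A)_2$ goes into $\mathcal N''$, and the rest into $\mathcal N'$. Apply Young's inequality in $\xi$ and in $\alpha$, with the factor of lower frequency in $L^1$. That factor is controlled by \eqref{jetlow}, since $\|\jb\xi^{p_0}\widehat F\|_{L^1}\lesssim\|F\|_{H^{p_0+2}}$. This proves \eqref{N1} and \eqref{N2}.

By \eqref{N1}, \eqref{phiD} and \eqref{WD}, the contribution of $\mathcal N'$ is $\ls\e\Di^{1/2}(\Di^{1/2}+\e t^{-1})$. By \eqref{N2}, $|\xi|\le\nu/\rho$ and \eqref{loss}, the contribution of $\mathcal N''$ is $\ls\e\Di$.

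\begin{proof}[Proof of Proposition \ref{boot}]
The first two bounds in \eqref{H} were improved in Section \ref{sec:low}. The five steps above give
\[
\frac12\frac d{dt}\En\le-\Big(c_1-Cc-\frac C{cm_0}-C(c,m_0)\e-\frac{C_{t_*}}N\Big)\Di+C(c,m_0)\,\e^3t^{-2}.
\]
Choose $c$, then $m_0$, then $\e_0$, and finally $N$, so that the expression in parentheses is positive. Only $N$ depends on $t_*$. Then $\En\le\e^2+C(c,m_0)\e^3\le2\e^2$, after reducing $\e_0$ if necessary.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec:end}
By Proposition \ref{boot} and continuity, \eqref{H} holds on $[1,t_*]$. The bounds \eqref{Wlow}--\eqref{vt} do not involve $N$, and $t_*$ is arbitrary, so they hold for all $t\ge1$. The parameters are now fixed, and we no longer distinguish $\ls$ from $\lesssim$. We shall use that $P/T\le1/t$.

By \eqref{udot}, $u$ converges to a function $u_\infty$ with
\[
|u-u_\infty|\lesssim\e P^3T^{-2},\qquad|\p_y^iu_\infty|\lesssim\e P^3\quad(i\le s).
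\]
Hence $U_\infty=U_0+u_\infty$ is $O(\e)$-close to $U_0$ in $C^2([-1,1])$. In the original variables, \eqref{phipt} gives $|\p_\varphi\phi|\lesssim\e P^3T^{-2}$ and $|\p_y\phi|\lesssim\e P^3T^{-1}$. Since
\[
V_\theta=\frac{\p_\varphi\phi}{\sqrt{1-z^2}},\qquad V_\varphi=\sqrt{1-z^2}\,(U_0+u)+\frac{\p_y\phi}{\sqrt{1-z^2}},
\]
we obtain \eqref{damping}.

Next, \eqref{eqg} and \eqref{Wlow}--\eqref{vt} give $|\p_tg|\lesssim\e P^3T^{-2}$ at fixed $(x,v)$. So $g$ has a limit $g_\infty(x,v)$, and
\begin{equation}\label{ginf}
|g-g_\infty|\lesssim\e P^2T^{-1},\qquad|\p_{x,w}^\mu g_\infty|\lesssim\e P^2\quad(|\mu|\le s-2).
\end{equation}
Moreover $|v-U_\infty|\le|W|+|u-u_\infty|\lesssim\e P^3T^{-2}$. Thus $x$ differs from $\varphi-tU_\infty$, and $w$ from $\artanh U_\infty$, by $O(\e/t)$. This proves \eqref{scattering} with
\[
\omega_\infty(\varphi,z)=\Omega_0(z)+g_\infty(\varphi,U_\infty(z)).
\]
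By \eqref{ginf}, the last term vanishes to fourth order at the poles and has norm $O(\e)$ in $C^2(\Sph)$. It remains to undo the normalizations. The shift of the initial time only replaces $\omega_\infty(\varphi,z)$ by $\omega_\infty(\varphi-U_\infty(z),z)$. \qed

\section{Long-time dynamics near Rossby--Haurwitz flows}\label{sec:cons}
\subsection{Rigidity and loss of compactness}
\begin{proof}[Proof of Corollary \ref{corRH}]
Theorem \ref{main} applies to $\Psi_*$. By \eqref{damping}, the $L^2$ norm of the non-zonal part of the velocity tends to zero. For each class of solutions listed, this norm returns arbitrarily close to its initial value at arbitrarily large times. Hence it is zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corloss}]
Since $U_\infty'\neq0$, the weak convergence to $\bar\omega_\infty$ follows from \eqref{scattering} and the Riemann--Lebesgue lemma. Also
\[
\|\omega(t)-\bar\omega_\infty\|_{L^2}\longrightarrow\|\omega_\infty-\bar\omega_\infty\|_{L^2}.
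\]
If the orbit is precompact, then $\omega_\infty$ is therefore zonal, and $\omega(t)\to\omega_\infty$ uniformly. In that case $\omega_\infty$ is equimeasurable with $\omega_0$.

In case (i), $\omega_\infty$ is strictly monotone in $z$, because $|\p_z(\omega_\infty-\Omega_0)|\lesssim\e$ by \eqref{ginf}. It is thus the unique maximizer, or the unique minimizer, of $\int_{\Sph}z\,\omega$ among its rearrangements. This integral is conserved by \eqref{euler}. So $\omega_0=\omega_\infty$ is zonal, a contradiction.

In case (ii), suppose for instance that the maximum of $\Omega$ is not attained at a pole. For small $\e$, the zonal $C^2$ function $\omega_\infty$ attains its maximum along a parallel. The set where it is within $\delta$ of its maximum then has area at least a constant times $\delta^{1/2}$ for small $\delta$. For the Morse function $\omega_0$ this area is $O(\delta)$, again a contradiction.
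\end{proof}

Case (i) includes $\Psi=\alpha z+\beta Y_2^0$ with $\alpha+\gamma\neq0$ and $\beta\neq0$ small. Thus, arbitrarily near such a rigid rotation $\alpha z$, there are zonal flows around which every sufficiently small and sufficiently symmetric non-zonal analytic perturbation mixes.

\subsection{On the sharpness of Theorem \ref{main}}
Neither of the two structural hypotheses can simply be dropped. For $\Psi=\alpha z$, where $\Psi''=0$, the datum $\alpha z+\e Y_m^m$ is a steady or travelling Rossby--Haurwitz wave for every $m\geq1$. So there is no damping in any symmetry class. For $\Psi=\Psi_*$, the steady states $\Psi_*+\e Y_2^2$ and those of \cite{Nualart} show that the conclusion is false for $m=1$ and $m=2$.

On the other hand, smallness can be traded for symmetry. If $\psi_0$ is $m$-fold symmetric, then
\[
\|\psi_0-\bar\psi_0\|_\lambda\le e^{-\lambda m}\|\psi_0\|_{2\lambda},
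\]
and $\e_0$ does not depend on $m$. Taking $\Psi=\bar\psi_0$, we see that the conclusions hold for every $m$-fold symmetric datum in a given ball of $\G_{2\lambda}$ with $|\p_z^2\bar\psi_0|$ above a given positive constant, once $m$ is large enough.

We have not determined the optimal $m_0$, and the value produced by the proof is very large. Its size is used in three ways. It makes the Biot--Savart law almost local in the Mercator variable (Lemma \ref{elliptic}), it spaces out the echoes (Step 1), and it replaces a spectral assumption on the linearized operator (Step 3). Whether damping holds near $\Psi_*$ for every $m\ge3$ when $\gamma=0$ is left open.

\end{document}
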